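\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Non-trivial Hamiltonian families]{Non-trivial Hamiltonian families of rational surfaces and blown-up $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

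\begin{abstract}
We show that the fundamental group of the Hamiltonian diffeomorphism group of a closed, simply-connected symplectic manifold need not be finitely generated. Our examples are integral symplectic forms on $\CP^2$ blown up at eleven or more points and on a $K3$ surface blown up at two or more points. For these forms every group $\pi_k(\Ham)$, $k \ge 1$, splits off an infinite direct sum of copies of $\bZ$, all of whose elements are smoothly trivial. We detect these classes by families Gromov invariants, which we evaluate using a family of flat K\"ahler structures.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed, simply-connected symplectic manifold. The Hamiltonian group $\Ham(M,\omega)$ is then the identity component of the symplectomorphism group $\Symp(M,\omega)$. A basic question about its topology is whether $\pi_1(\Ham(M,\omega))$ must be finitely generated. The following results bear on this question.

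\begin{itemize}
\item{The rational homotopy groups of $\Ham$ have been computed for a number of rational surfaces, and they have finite rank \cite{gro,abr,am,lp}. For many blow-ups of $\CP^2$ the symplectomorphism group is governed by configuration spaces of points \cite{llw,akp1,akp2}.}
\item{K\c{e}dra \cite{ked} and McDuff \cite{mcd4} constructed classes in $\pi_*(\Symp)$ of a blow-up by moving the blown-up point. In this way the rank of $\pi_1(\Ham)$ can be made to exceed any given number.}
\item{Sheridan--Smith \cite{shsm} and Smirnov \cite{sm1} found $K3$ surfaces whose symplectic Torelli group is infinitely generated. These results concern $\pi_0(\Symp)$.}
\item{Du \cite{du} obtained infinitely generated homotopy groups of $\Symp$ in even degrees, for blow-ups of tori, $K3$ surfaces and Enriques surfaces whose K\"ahler class satisfies an irrationality condition.}
\end{itemize}

We answer the question in the negative, and do so in all degrees at once. Write $\bZ^\infty$ for the direct sum of countably infinitely many copies of $\bZ$.

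\begin{theorem}\label{thm:main}
Let $M$ be $\CP^2 \# n \overline{\CP}^2$ with $n \ge 11$, or $K3 \# n \overline{\CP}^2$ with $n \ge 2$. There is a symplectic form $\omega$ on $M$, with integral cohomology class, such that for every $k \ge 1$ the group $\pi_k(\Ham(M,\omega))$ has a direct summand $\bZ^\infty$ which maps to zero in $\pi_k(\Diff(M))$. In the first case $(M,\omega)$ is, up to scale, a smooth projective surface with its Fubini--Study form.
\end{theorem}

As far as we know, these are the first closed, simply-connected symplectic manifolds of any dimension for which $\pi_1(\Ham)$ is not finitely generated. We also know of no earlier example in which all the homotopy groups of $\Ham$ have infinite rank.

Our method is modelled on Baraglia's proof \cite{bar} that $\pi_1(\Diff(K3))$ has a summand $\bZ^\infty$ (see \cite{lin} for other smooth $4$-manifolds). In that proof a contractible parameter space contains infinitely many walls, and each wall carries a families invariant. The invariants are evaluated on a sphere of Ricci flat metrics linking one wall, where a vanishing theorem leaves nothing but the linking number.

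In \cite{bar} the walls are indexed by cohomology classes. Ours all belong to a single class. Let $\cJ$ be the contractible space of $\omega$-compatible almost complex structures, let $E_1,E_2$ be two of the exceptional classes and set
\[
\cZ = \{ J \in \cJ \; | \; E_1 - E_2 \text{ is represented by a $J$-holomorphic sphere} \}.
\]
For the forms we consider, $\cZ$ is closed and has codimension $2$. Its components will be our walls. Since they are disjoint, they give an invariant with values in a wedge rather than a product, and this is what detects the higher homotopy groups. Let $W = \bigvee_{j \in \bZ} \CP^\infty$.

\begin{theorem}\label{thm:intro2}
Each locally constant function $\ell : \cZ \to \bZ$ determines homomorphisms
\[
\Phi_\ell : \pi_k(\Ham(M,\omega)) \to \pi_k(\Omega W), \quad k \ge 1,
\]
which preserve Samelson products.
\end{theorem}

To tell the components of $\cZ$ apart we use a second wall, which lies in $\cJ \times M$. It consists of the pairs $(J,x)$ such that $x$ lies on a $J$-holomorphic torus of a certain kind. The exceptional curves in the classes $E_1$ and $E_2$ never meet these tori, and over $\cZ$ they meet each other. So we can record how often one has wound around the tori, relative to the other, by the time they collide. This defines a function $\ell$. We evaluate it using a circle of flat K\"ahler structures on $T^2 \times \bC$ which links the second wall once, with the following outcome.

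\begin{theorem}\label{thm:intro3}
There is a locally constant function $\ell : \cZ \to \bZ$ and a symplectomorphism $\tau$ of $(M,\omega)$, smoothly isotopic to the identity, such that $\ell(\tau^* J) = \ell(J) + 1$ for all $J \in \cZ$.
\end{theorem}

Theorem \ref{thm:main} follows by conjugating one Hamiltonian loop by powers of $\tau$ and taking Samelson products.

Several ingredients are due to others. The use of strata such as $\cZ$ goes back to Gromov and Abreu \cite{gro,abr}, and linking numbers with such strata to Kronheimer \cite{kro}. The loop that we conjugate is of the kind studied in \cite{ked,mcd4}. The map $\tau$ is a version of the elliptic twist of Shevchishin--Smirnov \cite{ss,sm2}. We build it from Polterovich's linear embeddings of large balls in $T^2 \times \bR^2$ (see \cite{guth}). In the rational case we also use braided symplectic tori \cite{fs,ep}, which we distinguish by the fundamental groups of their complements as in \cite{smith}. A different refinement of Gromov invariants beyond homology classes appears in \cite{spa}.

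The paper is organised as follows. In \textsection \ref{sec:inv} we describe the manifolds, prove Theorem \ref{thm:intro2} and define $\ell$. In \textsection \ref{sec:flat} we introduce the flat family, use it to prove Theorem \ref{thm:intro3}, and then deduce Theorem \ref{thm:main}.

\section{The families Gromov invariants}\label{sec:inv}

Let $X$ be a rational elliptic surface or an elliptic $K3$ surface, with a section $P$ and with all fibres irreducible. We refer to these as the rational case and the $K3$ case. Let $F$ be the fibre class. We identify homology with cohomology by Poincar\'e duality, and $D(R) \subset \bC$ denotes the closed disc of radius $R$.

The class $\kappa = P + 3F$ is ample and $\kappa \cdot F = 1$. Choose a K\"ahler form in this class. A smooth fibre $T_0$ has a neighbourhood symplectomorphic to the product of $\bR^2/\bZ^2$ with a small disc. Let $N > 5$ be an integer. Take a non-negative, rotationally symmetric $2$-form of integral $N$ supported in the interior of the disc, and add its pullback to the K\"ahler form. We get a symplectic form $\omega_X$ in the ample class $\kappa + NF$, for which $T_0$ has a tubular neighbourhood symplectomorphic to
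\begin{equation}\label{equ:nbhd}
\bR^2/\bZ^2 \times D(R'), \quad \pi R'^2 > N.
\end{equation}

Let $r \ge 2$ and let $(M,\omega)$ be the blow-up of $(X,\omega_X)$ along $r$ disjoint balls of capacities $\lambda_1 = 5$ and $\lambda_2 = \dots = \lambda_r = 4$. In this section $N$ and the balls are arbitrary. They will be chosen in \textsection \ref{sec:flat}. The class $[\omega]$ is integral and
\[
\omega(F) = 1, \quad \omega(E_1) = 5, \quad \omega(E_j) = 4 \; \text{ for } j \ge 2,
\]
where $E_1, \dots , E_r$ are the classes of the exceptional divisors. We set $m = 3$ in the rational case and $m = 1$ in the $K3$ case.

We use Gromov compactness, positivity of intersections, the adjunction inequality, and transversality and orientations for simple curves in families, for which see \cite{ms,wen}. A class is {\em exceptional} if it is represented by an embedded symplectic sphere of square $-1$. The set of exceptional classes is invariant under deformation of the symplectic form, and distinct exceptional classes have non-negative intersection. An exceptional class is represented by a stable sphere for every $J$, and by an embedded sphere if all simple $J$-holomorphic spheres are regular. We also need the following result of Pinsonnault \cite[Lemma 1.2]{pin}.

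\begin{itemize}
\item[($*$)]{On a closed symplectic $4$-manifold not diffeomorphic to $\CP^2 \# \overline{\CP}^2$, an exceptional class of least area is represented by an embedded $J$-holomorphic sphere for every tame $J$.}
\end{itemize}

\begin{lemma}\label{lem:exc}
Let $J \in \cJ$.
\begin{itemize}
\item[(1)]{All stable $J$-holomorphic spheres in the class $E_j$ have the same image $\Sigma_j(J)$. For $j \ge 2$ it is an embedded sphere. The curve $\Sigma_1(J)$ is either an embedded sphere, or the union of some $\Sigma_j(J)$, $j \ge 2$, with an embedded sphere in the class $E_1 - E_j$ meeting it transversally at one point.}
\item[(2)]{Every stable $J$-holomorphic curve in the class $mF$ is disjoint from all the $\Sigma_j(J)$.}
\end{itemize}
\end{lemma}
\begin{proof}
We first check that an exceptional class $E$ other than $E_1, \dots , E_r$ has area greater than $5$. In the $K3$ case there is no such class. Indeed, distinct exceptional classes on a manifold which is not rational or ruled are orthogonal \cite{mcd1}, and $H_2(X;\bZ)$ is even. In the rational case put $\mu_j = E \cdot E_j \ge 0$. Since $c_1(M) = F - \sum E_j$, we have $F \cdot E = 1 + \sum \mu_j$. Also $\kappa \cdot E \ge 0$, because $\omega$ deforms to symplectic forms in classes arbitrarily close to $\kappa$. Hence
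\[
\omega(E) = \kappa \cdot E + N + \sum_j (N - \lambda_j)\mu_j > 5.
\]

By ($*$), each $E_j$ with $j \ge 2$ is represented by an embedded sphere $\Sigma_j(J)$, and these spheres are disjoint. A stable sphere in the class $E_j$ must contain $\Sigma_j(J)$ since $E_j^2 < 0$, and then it equals $\Sigma_j(J)$ by area.

Let $C$ be a stable sphere in the class $E_1$. If $C$ contains some $\Sigma_j(J)$ with $j \ge 2$, then the rest of $C$ has area $1$. So the rest is a simple sphere in the class $E_1 - E_j$. It is embedded by adjunction, and $(E_1 - E_j) \cdot E_j = 1$. Otherwise $C$ is disjoint from $\Sigma_2(J), \dots , \Sigma_r(J)$. Blow these spheres down, and choose a compatible almost complex structure on the result which agrees with $J$ near $C$. Now $E_1$ is the exceptional class of least area, so $C$ is an embedded sphere by the argument of the previous paragraph. Any two of the classes $E_1, E_1 - E_2, \dots , E_1 - E_r$, equal or not, have negative intersection. It follows that the image of $C$ is unique. This proves (1).

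A stable curve $C$ in the class $mF$ has area at most $3$, so it contains no sphere in any of the classes $E_j$. As $F \cdot E_j = 0$, it is disjoint from every such sphere. In particular $C$ does not contain a sphere in a class $E_1 - E_j$, since that sphere meets $\Sigma_j(J)$. As $F \cdot (E_1 - E_j) = 0$, it is disjoint from that sphere too. This proves (2).
\end{proof}

We now count spheres in the class $S = E_1 - E_2$. Let $\xi_j \in \pi_1(\Omega W) = \pi_2(W)$ be the generator given by the $j$-th copy of $\CP^\infty$. Given a locally constant function $\ell : \cZ \to \bZ$, we call $\ell(J)$ the {\em label} of $J$. The following is a more precise form of Theorem \ref{thm:intro2}.

\begin{theorem}\label{thm:pt}
Let $\ell : \cZ \to \bZ$ be locally constant. There are homomorphisms $\Phi_\ell : \pi_k(\Ham(M,\omega)) \to \pi_k(\Omega W)$, $k \ge 1$, which preserve Samelson products and have the following properties for $\psi \in \pi_1(\Ham(M,\omega))$.
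\begin{itemize}
\item[(1)]{$\Phi_\ell(\psi) = \sum_j n_j \xi_j$, where $n_j$ is the signed number of fibrewise holomorphic spheres of class $S$ and label $j$ in the bundle over $S^2$ with clutching function $\psi$.}
\item[(2)]{If $f$ is a symplectomorphism fixing $S$, then $\Phi_\ell(f^{-1} \psi f) = \Phi_{\ell \circ f^*}(\psi)$.}
\end{itemize}
\end{theorem}
\begin{proof}
Since $\omega(S) = 1$, spheres in the class $S$ are simple and cannot bubble. They are embedded by adjunction, and there is at most one for each $J$ because $S^2 = -2$.

Consider a bundle with fibre $(M,\omega)$ and structure group $\Ham(M,\omega)$ over a compact manifold $B$, possibly with boundary. For a generic family $\{J_b\}$ of compatible almost complex structures on the fibres, the families moduli space of spheres in the class $S$ is a compact manifold of dimension $\dim(B) - 2$. Its projection to $B$ is injective. The projection is also an immersion, since a real linear Cauchy--Riemann operator on a line bundle of degree $-2$ has no kernel. So the moduli space is a compact submanifold $Z_B \subset B$ of codimension $2$, transverse to $\partial B$. The canonical orientation of the determinant line co-orients it.

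The group $\Ham(M,\omega)$ is path-connected, so it preserves $\ell$. Hence each component of $Z_B$ has a well-defined label. Regard $\CP^\infty$ as the Thom space of the universal oriented plane bundle, and apply the Pontryagin--Thom construction to $Z_B$, sending the components with label $j$ to the $j$-th summand of $W$. This gives a map $B \to W$.

The same construction over $B \times [0,1]$ shows that the homotopy class of this map depends only on the bundle. It is natural under pullback, because any map $B' \to B$ can be made transverse to $Z_B$, and then the pullback of $\{J_b\}$ is regular. Every finite complex $K$ is homotopy equivalent to a compact manifold with boundary. So we have a natural transformation
\[
[K , B\Ham(M,\omega)] \to [K , W]
\]
on finite complexes. Both targets are simply-connected, so basepoints can be ignored. Define $\Phi_\ell$ by taking $K = S^{k+1}$. Naturality for maps from a sphere to a wedge of two spheres shows that $\Phi_\ell$ preserves sums and Whitehead products. The latter correspond to Samelson products on loop spaces.

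Property (1) holds by construction. The bundles given by $\psi$ and $f^{-1}\psi f$ are isomorphic by a map equal to $f$ over each hemisphere. Pulling back $\{J_b\}$ by this map gives (2).
\end{proof}

Our next task is to construct a function $\ell$. In the rational case this requires a lemma on braided tori. Let
\[
\Pi = \langle a_1 , a_2 , a_3 \; | \; a_1 a_2 a_3 \rangle.
\]
The braid group $B_3$ acts on $\Pi$ by Artin's formulas: $\sigma_i$ sends $a_i$ to $a_i a_{i+1} a_i^{-1}$, sends $a_{i+1}$ to $a_i$ and fixes the remaining generator. The element $\delta = \sigma_1 \sigma_2$ acts by
\begin{equation}\label{equ:delta}
a_1 \mapsto a_1 a_2 a_1^{-1}, \quad a_2 \mapsto a_1 a_3 a_1^{-1}, \quad a_3 \mapsto a_1,
\end{equation}
and $\delta^3$ acts trivially.

\begin{lemma}\label{lem:braid}
Let $T$ be an embedded torus in a $4$-manifold $Y$, with tubular neighbourhood $T \times \bC$ and simply-connected complement. Let $C \subset T \times \bC$ be an embedded torus which projects to $T$ as a $3$-fold covering. Then $\pi_1(Y \setminus C)$ is the quotient of $\Pi$ by the relations $b(a) = a$, where $a \in \Pi$ and $b$ runs over the image of the monodromy $\pi_1(T) \to B_3$. If the three points of $C$ in a fibre are never collinear, then $\pi_1(Y \setminus C)$ is cyclic.
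\end{lemma}
\begin{proof}
The complement of $C$ in $T \times \bC$ fibres over $T$ and has a section near infinity. So its fundamental group is the semidirect product of the free group on $a_1,a_2,a_3$ with $\pi_1(T)$. By van Kampen's theorem, gluing in the rest of $Y$ kills $\pi_1(T)$ and $a_1a_2a_3$ and has no other effect. This gives the presentation.

The space of unordered non-collinear triples in $\bC$ is homotopy equivalent to a circle. A generator of its fundamental group is the rotation of an equilateral triangle through $2\pi/3$, which is conjugate to $\delta$. So in the non-collinear case we may assume that the monodromy lies in $\langle \delta \rangle$. As $C$ is connected, it contains $\delta^j$ for some $j$ prime to $3$. Hence the relations $\delta(a) = a$ hold, and (\ref{equ:delta}) gives $a_1 = a_2 = a_3$.
\end{proof}

\begin{definition}
Let $C \subset M$ be an embedded torus in the class $mF$. In the rational case we call $C$ {\em admissible} if $\pi_1(M \setminus C)$ is non-abelian, and the {\em type} of $C$ is then the isomorphism class of this group. In the $K3$ case every such $C$ is admissible and all have the same type.
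\end{definition}

Let $\cU \subset \cJ \times M$ be the set of pairs $(J,x)$ such that no stable $J$-holomorphic curve of genus $1$ in the class $mF$ passes through $x$. It is open by Gromov compactness. Given a smooth map $b \mapsto (J_b , x_b)$ from a manifold $B$ to $\cJ \times M$, let $\mathcal{M}(B)$ be the space of pairs $(b,C)$, where $C$ is an admissible $J_b$-holomorphic torus containing $x_b$.

\begin{proposition}\label{prop:compact}
Let $B$ be compact and oriented, of dimension at most $3$. For a generic map $B \to \cJ \times M$, the space $\mathcal{M}(B)$ is a compact oriented manifold of dimension $\dim(B) - 2$ with boundary $\mathcal{M}(\partial B)$. The type is locally constant on it.
\end{proposition}
\begin{proof}
Only compactness needs proof. For a generic family, the simple curves of genus $g \le 1$ in a class $A$ form a manifold of dimension $2(c_1(A) + g - 1) + \dim(B)$. Passing through $x_b$ lowers the dimension by $2$. Hence every such curve satisfies
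\begin{equation}\label{equ:ind}
c_1(A) + g \ge 0, \quad \text{and} \quad c_1(A) + g \ge 1 \; \text{ if it passes through } x_b.
\end{equation}
Take a sequence $(b_i , C_i)$ in $\mathcal{M}(B)$ converging to a stable curve $C$ over $b$.

In the $K3$ case $C$ has area $1$, so it has one non-constant component, which is simple. This component has genus $1$ by (\ref{equ:ind}) and is embedded by adjunction. So $(b,C) \in \mathcal{M}(B)$.

Now consider the rational case. Let $A$ be the class of the simple curve underlying a non-constant component of $C$. By Lemma \ref{lem:exc} we have $A \in H_2(X;\bZ)$, so $c_1(A) = F \cdot A$. Suppose that $F \cdot A < 0$. Then (\ref{equ:ind}) gives $F \cdot A = -1$ and $g = 1$, and adjunction gives $A^2 = 2j-1$ with $j \ge 0$. The class $e = -A - jF$ satisfies $e^2 = -1$ and $F \cdot e = 1$. On the complex surface $X$ we have $\chi(e) = 1$, and $h^2(e) = h^0(-F-e) = 0$ because $F$ is nef. So $e$ is effective, and $\omega(A) = -\omega(e) - j < 0$. This is impossible.

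Thus $F \cdot A \ge 0$ for every component. Since $F^2 = 0$, equality holds for every component. A component through $x_b$ has $g=1$ by (\ref{equ:ind}), and hence non-negative square. The intersection form on $F^\perp$ is negative semi-definite with radical $\bZ F$. So the image of this component is an embedded torus $T$ whose class is a multiple of $F$. A component with a different image would be disjoint from $T$. As $C$ is connected, its image is $T$. Spheres map to $T$ by constant maps, so stability implies that the domain of $C$ is a smooth torus and the convergence is smooth. If $[T] = 3F$, then $T$ is isotopic to $C_i$ for large $i$ and $(b,T) \in \mathcal{M}(B)$.

It remains to rule out the case that $[T] = F$ and $C$ is an unbranched triple covering $T' \to T$. The argument is in the spirit of \cite{tau}. First, $M \setminus T$ is simply-connected. To see this, choose an almost complex structure which equals $J_b$ on a tubular neighbourhood of $T$ and is generic elsewhere. Every non-constant holomorphic sphere leaves the neighbourhood, so all simple spheres are regular. The exceptional class $P$ is therefore represented by an embedded sphere, which meets $T$ transversally at one point. So the meridian of $T$ is null-homotopic in $M \setminus T$.

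Identify a neighbourhood of $T$ with a neighbourhood of the zero section in a $J_b$-invariant normal bundle. Let $\nu$ be the pullback of this bundle to $T'$ and let $\gamma$ generate the deck group. For large $i$, the torus $C_i$ is the image of a section $f_i$ of $\nu$, and $f_i \to 0$ smoothly. The sections $f_i$ and $\gamma^* f_i$ are distinct, and both solve the equation which says that the graph is $J_{b_i}$-holomorphic. Subtracting, we find that
\[
h_i = \frac{ f_i - \gamma^* f_i }{ \| f_i - \gamma^* f_i \|_{C^0} }
\]
solves a linear first order equation. Its coefficients converge to those of the normal operator $\mathcal{D}$, which is a $\gamma$-invariant real linear Cauchy--Riemann operator on $\nu$. By elliptic estimates a subsequence of the $h_i$ converges uniformly to some $h \neq 0$ with
\[
\mathcal{D}h = 0, \quad h + \gamma^* h + (\gamma^2)^* h = 0.
\]
If $\gamma^* h = ch$ with $c$ real, then $c^3 = 1$, so $c = 1$ and $h = 0$. Hence $h$ and $\gamma^* h$ are linearly independent over $\bR$. A non-zero element of $\ker \mathcal{D}$ has no zeros, because its zeros count positively and $\deg(\nu) = 0$. So $h$ and $\gamma^* h$ are linearly independent at every point. The same is then true of $h_i$ and $\gamma^* h_i$ for large $i$. This says that the three points of $C_i$ in each normal fibre are not collinear. By Lemma \ref{lem:braid} the group $\pi_1(M \setminus C_i)$ is cyclic, which contradicts admissibility.
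\end{proof}

Represent a class in $H_2(\cJ \times M , \cU ; \bZ)$ by a generic map of a compact oriented surface $B$ with boundary in $\cU$. For each type $G$, count the points of $\mathcal{M}(B)$ of type $G$ with signs. By Proposition \ref{prop:compact} the result is invariant under oriented bordism, which agrees with homology in this degree. We obtain homomorphisms
\[
I_G : H_2(\cJ \times M , \cU ; \bZ) \to \bZ,
\]
only finitely many of which are non-zero on any given class. We call the type $G$ {\em null} if $I_G$ vanishes on the image of $H_2(\cJ \times M ; \bZ) = H_2(M ; \bZ)$.

\begin{proposition}\label{prop:null}
In the rational case all but finitely many types are null. In the $K3$ case the unique type is null.
\end{proposition}
\begin{proof}
The first statement holds because $H_2(M;\bZ)$ is finitely generated. In the $K3$ case, taking $J_b$ to be constant shows that $I_G(A) = \pm (F \cdot A) Gr(F)$ for $A \in H_2(M;\bZ)$. Here $Gr(F)$ is the signed number of tori in the class $F$ for a generic $J$. Since $\omega(F) = 1$, this is the Gromov invariant of Taubes, which is unchanged by deformations of the symplectic form \cite{tau}. We can deform $\omega$ to a K\"ahler form on a blow-up of a $K3$ surface containing no curves. Hence $Gr(F) = 0$.
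\end{proof}

Fix a null type $G$. Since $H_1(M;\bZ) = 0$, the exact sequence of the pair shows that $I_G$ descends to a {\em linking number}
\[
\lk : H_1(\cU ; \bZ) \to \bZ.
\]
It is preserved by every symplectomorphism fixing $F$. Let $\widetilde{\cU} \to \cU$ be the principal $\bZ$-bundle with holonomy $\lk$. For $i = 1,2$ put
\[
\cE_i = \{ (J,x) \; | \; x \in \Sigma_i(J) \}.
\]
By Lemma \ref{lem:exc} we have $\cE_i \subset \cU$.

\begin{lemma}\label{lem:sec}
The bundle $\widetilde{\cU}$ has a continuous section $\eta_i$ over $\cE_i$, unique up to adding an integer.
\end{lemma}
\begin{proof}
Let $J \in \cJ$. The curve $\Sigma_i(J)$ is a sphere or a wedge of two spheres, so it has arbitrarily small simply-connected open neighbourhoods $O$. We can choose such an $O$ and a contractible neighbourhood $\mathcal{O}$ of $J$ with $\mathcal{O} \times O \subset \cU$. By Gromov compactness and Lemma \ref{lem:exc}, we can also arrange that $\Sigma_i(J') \subset O$ for all $J' \in \mathcal{O}$. The bundle is trivial over $\mathcal{O} \times O$. It follows that its sections over the connected sets $\{J\} \times \Sigma_i(J)$ form a principal $\bZ$-bundle over $\cJ$. Since $\cJ$ is contractible, the lemma follows.
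\end{proof}

If $J \in \cZ$, then $\Sigma_1(J)$ is the union of $\Sigma_2(J)$ and the sphere in the class $S$. So both $\eta_1$ and $\eta_2$ are defined on $\{J\} \times \Sigma_2(J)$.

\begin{definition}\label{def:label}
Define $\ell : \cZ \to \bZ$ by
\[
\eta_1(J,x) = \eta_2(J,x) + \ell(J), \quad x \in \Sigma_2(J).
\]
This is independent of $x$ and locally constant in $J$.
\end{definition}

\section{The flat family}\label{sec:flat}

Give $\bC^2$ its standard symplectic form and coordinates $(u,w)$, where $u = \alpha + i\beta$. For $z \in \bC$ define a real linear map
\[
\Psi_z(u,w) = (c u + z \overline{w} , \; c w + z \overline{u}), \quad c = \sqrt{1 + |z|^2}.
\]
A direct calculation shows that $\Psi_z$ is symplectic, with inverse $\Psi_{-z}$. Let $J_z$ and $g_z$ be the images under $\Psi_z$ of the standard complex structure and metric. They are translation invariant, so they define a flat K\"ahler structure on $T_m \times \bC$, where
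\[
T_m = \bC/(\bZ + im\bZ).
\]
The K\"ahler form does not depend on $z$. A lattice vector $(v,0)$ has $g_z$-length
\begin{equation}\label{equ:length}
| \Psi_{-z}(v,0) | = | (cv , -z\overline{v}) | = \sqrt{1 + 2|z|^2} \, |v|.
\end{equation}
Set $\rho = 6$. By (\ref{equ:length}), the injectivity radius of $g_z$ is always at least $1/2$, and it is greater than $4$ when $|z| = \rho$. Choose $L$ such that for all $|z| \le \rho$, a closed $g_z$-ball of radius $5$ centred at $(u_0,w_0)$ lies in the region $|w - w_0| < L$.

The following vanishing result plays the role that the Weitzenb\"ock formula plays in \cite{bar}.

\begin{lemma}\label{lem:flat}
Suppose that $T_m \times \{ |w - w_0| \le L \}$ is symplectically embedded in a symplectic $4$-manifold, and let $J$ be a compatible almost complex structure equal to $J_z$ on this region, where $|z| \le \rho$.
\begin{itemize}
\item[(1)]{If a closed, connected, non-constant $J$-holomorphic curve of area at most $3$ passes through $(0,w_0)$, then $z = 0$ and the image of the curve is $T_m \times \{w_0\}$.}
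\item[(2)]{The torus $T_m \times \{w_0\}$ at $z = 0$ is a regular point of the families moduli space of tori through $(0,w_0)$, with $z$ as the parameter.}
\end{itemize}
\end{lemma}
\begin{proof}
By monotonicity, a holomorphic curve through the centre of a flat ball of radius $1/2$ has area at least $\pi/4$ in the ball. If the curve contained points at distances $0,1,2,3$ from $(0,w_0)$, its area would be at least $\pi$. So it stays in the flat region. The real and imaginary parts of $w$ are linear functions, so they are harmonic on the curve, and therefore constant. Hence the image is $T_m \times \{w_0\}$. The plane $\{ (cv , -z\overline{v}) \}$ is a complex line only if $z = 0$. This proves (1).

The graph $w = w_0 + f(u)$ is $J_z$-holomorphic exactly when
\[
d(cu - z\overline{f}) \wedge d(cf - z\overline{u}) = 0.
\]
The linearisation of this equation and of the point constraint at $f = 0$, $z = 0$ is
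\[
(f,z) \mapsto \left( \frac{\partial f}{\partial \overline{u}} - z , \; f(0) \right).
\]
The kernel and cokernel of $\partial/\partial\overline{u}$ on $T_m$ are both given by the constants, so this map is an isomorphism.
\end{proof}

We want to place a large piece of $T_m \times \bC$ in $X$ so that the tori $T_m \times \{w\}$ have null type. In the rational case we do this by realising infinitely many types. Let $b = \sigma_2 \sigma_1^{-1} \in B_3$, and let $G_n$ be the quotient of $\Pi$ by the relations $b^n(a) = a$, $a \in \Pi$.

\begin{lemma}\label{lem:groups}
The groups $G_n$, for $n \ge 4$ prime to $3$, are non-abelian and pairwise non-isomorphic.
\end{lemma}
\begin{proof}
Let $s$ be the automorphism $a_1 \mapsto a_2 \mapsto a_3 \mapsto a_1$ of $\Pi$, let $\Gamma = \Pi \rtimes \langle s \rangle$ and put $t = a_1 s$. The relation $a_1a_2a_3 = 1$ becomes $t^3 = 1$, so
\[
\Gamma = \langle s , t \; | \; s^3 , t^3 \rangle.
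\]
By (\ref{equ:delta}), $\delta$ acts on $\Pi$ as conjugation by $t$. The braid $\sigma_2^2$ acts as conjugation by $a_2a_3 = a_1^{-1} = st^{-1}$. So $b = \sigma_2^2 \delta^{-1}$ acts as conjugation by $st$.

Let $g = (st)^n$. Then $G_n = \Pi/[g,\Pi]$. The image of $g$ generates $\Gamma/\Pi = \bZ/3$. Hence $[g,\Pi]$ is normal in $\Gamma$, and $\Gamma/[g,\Pi]$ is generated by $G_n$ and the central element $g$. It follows that $G_n$ maps onto the triangle group
\[
\Delta_n = \langle s , t \; | \; s^3 , t^3 , (st)^n \rangle
\]
with central kernel. For $n \ge 4$, $\Delta_n$ is a cocompact Fuchsian group, so its centre is trivial. Thus $\Delta_n$ is the quotient of $G_n$ by its centre. We recover $n$ as the largest order of a torsion element of $\Delta_n$.
\end{proof}

Put $R = (4r+2)L$ and $V = T_m \times D(R)$.

\begin{lemma}\label{lem:emb}
Let $N$ be sufficiently large. In the $K3$ case there is a symplectic embedding $V \to X$ taking $T_1 \times \{0\}$ to $T_0$. In the rational case, for every $n \ge 4$ prime to $3$, there is a symplectic embedding $V \to X$ taking each $T_3 \times \{w\}$ to a torus in the class $3F$ whose complement has fundamental group $G_n$.
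\end{lemma}
\begin{proof}
The $K3$ case follows from (\ref{equ:nbhd}). In the rational case, note that the permutation underlying $b$ is a $3$-cycle. So there is a smooth map $q : \bR/3\bZ \to \bC$ such that $q(\beta), q(\beta+1), q(\beta+2)$ are always distinct and have monodromy conjugate to $b$ over $\bR/\bZ$. Rescale $q$ so that these three points are always more than $2R$ apart. Then $q_n(\beta) = q(n\beta)$ has the same separation and the same image as $q$, and its monodromy is conjugate to $b^n$. Define $V \to \bR^2/\bZ^2 \times \bC$ by
\[
(\alpha , \beta , w) \mapsto \left( \alpha + {\rm Im}\big( \overline{q_n'(\beta)} \, w \big) , \; \beta , \; w + q_n(\beta) \right).
\]
This map is injective by the separation property. It is symplectic, since the terms involving $q_n'$ in the pullbacks of the two area forms cancel. Its image lies in (\ref{equ:nbhd}) once $R' > R + \max|q|$, a condition which does not involve $n$. The complement of $T_0$ is simply-connected because $X$ has a section, so Lemma \ref{lem:braid} gives the fundamental group.
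\end{proof}

Fix such an $N$, with $N > 25r^2$. Given one of these embeddings, we regard $V$ as a subset of $X$ and mark the points
\[
p_2 = (0,0), \quad y = (0,4L), \quad p_1 = (0,8L), \quad p_j = (0,4jL) \; \text{ for } 3 \le j \le r.
\]
Let $B_j$ be the closed $g_\rho$-ball of capacity $\lambda_j$ centred at $p_j$, and let $B_j^+$ be the concentric ball of radius $2$. The radius of $B_j$ is $\sqrt{\lambda_j/\pi} < 2$. We take $(M,\omega)$ to be the blow-up along $B_1 , \dots , B_r$. As in \cite{mp}, we realise $M$ as the complex blow-up $\pi : M \to X$ at the points $p_j$ with respect to $J_\rho$, where $\omega$ is K\"ahler over the $B_j^+$ and equals $\pi^*\omega_X$ elsewhere. A compatible almost complex structure on $X$ which equals $J_\rho$ on every $B_j^+$ lifts to an element of $\cJ$ for which $\pi$ is holomorphic. We use the same symbol for the lift.

In the rational case we still have to choose $n$. Cohomologous symplectic forms on a rational surface are diffeomorphic, and the space of symplectic embeddings of a given disjoint union of balls in a rational surface is connected \cite{mcd3} (see also \cite[\textsection 2.1]{akp1}). By the second of these facts, the blow-ups obtained from different values of $n$ are symplectomorphic by maps preserving $F$ and the $E_j$. So they have the same null types. By Proposition \ref{prop:null} and Lemma \ref{lem:groups}, we can choose $n$ so that $G = G_n$ is null. In both cases, $T_m \times \{4L\}$ is now an admissible torus in $M$ of null type $G$. We use this type to define $\lk$ and $\ell$.

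For $\theta \in [0,2\pi]$ put $z(\theta) = \rho e^{i\theta}$. The maps $\Psi_{z(\theta)} \Psi_\rho^{-1}$ define a loop of symplectic embeddings of $B_2^+$ in $V$. Extend it to a Hamiltonian isotopy $\phi_\theta$ of $X$ supported in the region $|w| < L$, with $\phi_0 = {\rm id}$. Then $\phi_{2\pi}$ is the identity on every $B_j^+$.

\begin{definition}
Let $\tau$ be the symplectomorphism of $(M,\omega)$ induced by $\phi_{2\pi}$.
\end{definition}

After possibly changing the sign of $\ell$, the next result gives Theorem \ref{thm:intro3}.

\begin{theorem}\label{thm:shift}
The map $\tau$ is smoothly isotopic to the identity. There is a sign $\epsilon = \pm 1$ such that $\ell(\tau^*J) = \ell(J) + \epsilon$ for all $J \in \cZ$.
\end{theorem}
\begin{proof}
The space of smooth embeddings of a ball in a manifold is weakly equivalent to the frame bundle. Our loop of embeddings has constant centre, and its loop of derivatives extends over the disc $|z| \le \rho$. So it is null-homotopic among smooth embeddings in the complement of the other balls. By isotopy extension, $\phi_{2\pi}$ is smoothly isotopic to the identity relative to the balls $B_j^+$. This proves the first statement.

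Let $\hat{\tau}(J,x) = (\tau^*J , \tau^{-1}(x))$. This map preserves $\cU$, $\cE_1$, $\cE_2$ and $\lk$, so it lifts to an automorphism $\tilde{\tau}$ of the principal bundle $\widetilde{\cU}$. By Lemma \ref{lem:sec} there are integers $n_1,n_2$ with $\tilde{\tau} \circ \eta_i = \eta_i \circ \hat{\tau} + n_i$. Definition \ref{def:label} then gives
\[
\ell(\tau^*J) = \ell(J) + n_2 - n_1.
\]
Let $\gamma$ be a path in $\cU$ from a point $v_1 \in \cE_1$ to a point $v_2 \in \cE_2$, and let $e_i$ be a path in $\cE_i$ from $v_i$ to $\hat{\tau}(v_i)$. Transporting $\eta_1(v_1)$ around the loop
\begin{equation}\label{equ:loop}
\gamma + e_2 - \hat{\tau}(\gamma) - e_1
\end{equation}
shows that this loop has holonomy $n_1 - n_2$. We will choose the paths so that its linking number is visibly $\pm 1$.

For a subset $A$ of the $w$-plane, let $A_L$ be its closed $L$-neighbourhood. Choose smooth functions $\chi , \chi' \ge 0$ supported in the interior of $D(R)$, with $\chi + \chi' \le 1$, such that
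\begin{align*}
\chi &= 1 \text{ on } \{0\}_L, & \chi &= 0 \text{ on } [4L , 4rL]_L, \\
\chi + \chi' &= 1 \text{ on } [0,4L]_L, & \chi + \chi' &= 0 \text{ on } [8L , 4rL]_L.
\end{align*}
For $|z|,|z'| \le \rho$, let $J(z,z')$ be the compatible almost complex structure on $V$ whose value at $(u,w)$ is $J_\zeta$, where
\[
\zeta = \chi(w) z + \chi'(w) z' + (1 - \chi(w) - \chi'(w))\rho.
\]
It equals $J_\rho$ near $\partial V$, and we extend it over $X$ independently of $z,z'$. Set
\[
K(\theta , z') = \phi_\theta^* J( z(\theta) , z').
\]
This equals $J_\rho$ on every $B_j^+$, so it lifts to $\cJ$. Note that $K(2\pi,\rho) = \tau^* K(0,\rho)$.

Let $c_1$ be the straight segment from $p_1$ to $y$, and let $c_2$ be the straight segment from $y$ to $p_2$. Consider the two squares in $\cJ \times M$ given by
\[
Q_1(\theta,t) = \big( K(\theta,\rho) , \, c_1(t) \big), \quad Q_2(\theta,t) = \big( K(\theta , z(\theta)) , \, \phi_\theta^{-1}(c_2(t)) \big).
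\]
Here an arc ending at $p_i$ is lifted to $M$ using its tangent direction at $p_i$.

Both squares lie in $\cU$. Indeed, a stable curve in the class $mF$ projects under $\phi_\theta \circ \pi$ to a connected holomorphic curve of area $m$ in $X$. The structure $J(z(\theta),\rho)$ equals $J_\rho$ over $[4L,8L]_L$, and the structure $J(z(\theta),z(\theta))$ equals $J_{z(\theta)}$ over $[0,4L]_L$. By Lemma \ref{lem:flat}, such a curve cannot meet $c_1$ in the first case or $c_2$ in the second.

Take $\gamma$ to be the union of the two edges $\theta = 0$. Then $\hat{\tau}(\gamma)$ is the union of the two edges $\theta = 2\pi$. Take $e_i$ to be the edge of $Q_i$ lying over $p_i$, which is a path in $\cE_i$. The two squares show that (\ref{equ:loop}) is homologous in $\cU$ to the difference of the two paths
\[
\theta \mapsto (K(\theta , z(\theta)) , y), \quad \theta \mapsto (K(\theta,\rho) , y).
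\]
This difference bounds the square
\[
Q(\theta,t) = \big( K(\theta , z'(\theta,t)) , \, y \big), \quad z'(\theta,t) = (1-t)\rho + t z(\theta),
\]
whose edges $\theta = 0$ and $\theta = 2\pi$ are constant.

Over $\{4L\}_L$ we have $K(\theta,z') = J_{z'}$. By Lemma \ref{lem:flat}, a stable curve in the class $mF$ passes through $y$ only when $z' = 0$. It is then the torus $T_m \times \{4L\}$, which has type $G$ and is regular with $z'$ as the parameter. The function $z'(\theta,t)$ vanishes only at $(\pi , 1/2)$, and it is a local diffeomorphism there. Hence $I_G(Q) = \pm 1$, and so $n_2 - n_1 = \pm 1$.
\end{proof}

We also need one Hamiltonian loop with a non-zero count of spheres. It is obtained by letting the second blown-up point run over the first exceptional divisor.

\begin{proposition}\label{prop:loop}
There is a class $\psi \in \pi_1(\Ham(M,\omega))$ such that, in the corresponding bundle over $S^2$, the total signed number of spheres in the class $S$ is $\pm 1$.
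\end{proposition}
\begin{proof}
Let $B'$ be the $g_\rho$-ball of radius $4$ centred at $p_1$. It is a standard symplectic ball, disjoint from $B_j$ for $j \ge 3$. Translate $B_2$ towards $B_1$ until the distance between their centres is first equal to $5/2$. The balls remain disjoint, and at the end both lie in the interior of $B'$. This isotopy does not change the blow-up up to symplectomorphism.

Let $Y$ be the toric manifold with moment polygon
\[
\{ (t_1,t_2) \; | \; t_1 \ge 0, \; t_2 \ge 0, \; t_1 + t_2 \ge 5, \; t_1 + 2t_2 \ge 9 \}.
\]
It is a twofold blow-up of $\bC^2$, and it agrees equivariantly with $\bC^2$ where $t_1 + t_2 > 9$. The edge from $(1,4)$ to $(9,0)$ gives a sphere of square $-1$ and area $4$, whose class we call $E_2$. The edge from $(0,5)$ to $(1,4)$ gives a sphere $C$ of square $-2$ and area $1$, whose class we call $E_1 - E_2$. Let $Y' \subset Y$ be the part where $t_1 + t_2 \le 16\pi$, so that $Y'$ agrees with $B'$ near the boundary.

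A generic compatible almost complex structure on $Y'$ which is standard near the boundary gives disjoint embedded spheres in the classes $E_1,E_2$. Blow them down. By the theorem of Gromov and McDuff \cite[Theorem 9.4.2]{ms}, the result is symplectomorphic to $B'$ by a map which is the identity near the boundary. The space of symplectic embeddings of two disjoint balls of given sizes in an open $4$-ball is connected \cite{mcd2,mcd3}. Therefore we may identify $M$ with the manifold obtained from $X$ by replacing $B'$ with $Y'$ and blowing up $B_3 , \dots , B_r$. Under this identification $[C] = S$.

Form the bundle $U(2) \times_{T^2} Y'$ over $U(2)/T^2 = S^2$. Near the boundary of the fibres it is trivialised by $[g,x] \mapsto gx$. So it extends by the product bundle to a symplectic bundle with fibre $(M,\omega)$. Let $\psi$ be its clutching function.

Choose a $T^2$-invariant compatible almost complex structure on $Y'$ which is toric near $C$ and standard near the boundary. It induces a family of almost complex structures for which each fibre contains exactly one sphere in the class $S$, namely its copy of $C$. The families moduli space is thus a copy of $S^2$, and it is cleanly cut out because $H^0(C;\nu_C) = 0$. The signed count is the Euler number of the obstruction bundle \cite[\textsection 7.2]{ms}, which is
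\[
U(2) \times_{T^2} H^1(C ; \nu_C).
\]
By Serre duality and adjunction, $H^1(C;\nu_C)$ is dual to $H^0(C ; K_Y|_C)$. The line bundle $K_Y|_C$ has degree zero, so we can read off the character of $T^2$ at a fixed point. At the vertex $(0,5)$ the tangent weights are $(0,1)$ and $(1,-1)$, up to a common sign. So the character is $\pm(1,0)$, and the obstruction bundle has degree $\pm 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The manifold $M$ is $\CP^2 \# (9+r)\overline{\CP}^2$ or $K3 \# r\overline{\CP}^2$, where $r \ge 2$ is arbitrary. Changing the sign of $\ell$ if necessary, we assume that $\epsilon = 1$ in Theorem \ref{thm:shift}.

Choose a generic family of almost complex structures on the bundle given by $\psi$. The finitely many labels which occur lie in an interval $[a , a+d)$, for some integers $a$ and $d > 0$. Set
\[
\ell' = \left\lfloor \frac{\ell - a}{d} \right\rfloor, \qquad \psi_j = \tau^{-dj} \psi \, \tau^{dj} \in \pi_1(\Ham(M,\omega)).
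\]
By Theorem \ref{thm:pt}, Theorem \ref{thm:shift} and Proposition \ref{prop:loop}, we have
\[
\Phi_{\ell'}(\psi_j) = \pm \xi_j.
\]
Since $\tau$ is smoothly isotopic to the identity, all the $\psi_j$ have the same image in $\pi_1(\Diff(M))$.

The Pontryagin ring $H_*(\Omega W ; \bZ)$ is the free product of the exterior algebras $H_*(\Omega \CP^\infty ; \bZ)$ \cite[Chapter 8]{bp}. So it has a basis consisting of the words in the $\xi_j$ in which adjacent letters are distinct. The Hurewicz map takes Samelson products to graded commutators, up to sign.

Fix $k \ge 1$. For each non-negative multiple $j$ of $k+1$, define the iterated Samelson product
\[
\gamma_j = \big\langle \cdots \big\langle \langle \psi_{j+1} - \psi_j , \, \psi_{j+2} \rangle , \psi_{j+3} \big\rangle , \dots , \psi_{j+k} \big\rangle \in \pi_k(\Ham(M,\omega)).
\]
For $k = 1$ this means $\psi_{j+1} - \psi_j$. Each $\gamma_j$ maps to zero in $\pi_k(\Diff(M))$, because its first entry maps to zero in $\pi_1(\Diff(M))$.

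Let $\varphi_j : \pi_k(\Ham(M,\omega)) \to \bZ$ be the homomorphism which applies $\Phi_{\ell'}$ and the Hurewicz map, and then takes the coefficient of the word $\xi_{j+1}\xi_{j+2} \cdots \xi_{j+k}$. On any given element only finitely many $\varphi_j$ are non-zero. Expanding the commutators, we find
\[
\varphi_i(\gamma_j) = \begin{cases} \pm 1 & \text{if } i = j, \\ 0 & \text{if } i \neq j. \end{cases}
\]
Therefore $\bigoplus_j \varphi_j : \pi_k(\Ham(M,\omega)) \to \bZ^\infty$ restricts to an isomorphism on the subgroup generated by the $\gamma_j$. This subgroup is the required direct summand.

It remains to show that $(M,\omega)$ is projective in the rational case. Since cohomologous symplectic forms on $M$ are diffeomorphic, it is enough to find a complex structure for which $[\omega]$ is ample. Let $X'$ be a small deformation of $X$ which is the blow-up of $\CP^2$ at nine very general points. On $X'$ the class $\kappa$ is ample, $F$ is nef, and the only irreducible curve whose class is a multiple of $F$ is the anticanonical cubic. The class $\Lambda = \kappa + NF$ is ample and $\Lambda^2 \ge 2N$.

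Let $x \in X'$ be very general. By Ein--Lazarsfeld \cite{el}, an irreducible curve $A$ of multiplicity $\mu \ge 1$ at $x$ satisfies $A^2 \ge \mu(\mu-1)$. As $A$ is not the cubic, the Hodge index theorem gives $F \cdot A \ge 1$, and so $\Lambda \cdot A \ge N$. If $\mu \ge 2$, it also gives $(\Lambda \cdot A)^2 \ge \Lambda^2 A^2 \ge N\mu^2$. So the Seshadri constant of $\Lambda$ at $x$ is at least $\sqrt{N} > 5r$.

Choose $r$ distinct very general points. Then $\Lambda - r\lambda_j E_j$ is ample on the blow-up of $X'$ at the $j$-th point. The blow-up at all $r$ points embeds in the product of these $r$ surfaces, so the sum of the $r$ classes is ample on it. This sum is $r[\omega]$.
\end{proof}

\begin{remark}
In the rational case our forms have $c_1(M) \cdot [\omega] = -4r$. So they lie outside the class of positive rational surfaces studied in \cite{llw}. The proof needs two exceptional spheres which are both larger than the tori being counted, and it gives no information about $\CP^2 \# n\overline{\CP}^2$ for $n \le 10$.
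\end{remark}

\end{document}
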